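\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\newtheorem{Corint}[Thmint]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Cs}{\mbox{${\rm C}^\ast$}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Prim}{Prim}

\title[Decreasing intersections of $\Ot$ and injective envelopes]
{Exact \Cs-algebras, decreasing intersections of Cuntz algebras $\Ot$,
and injective envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
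We show that the intersections of decreasing sequences of copies of the
Cuntz algebra $\Ot$ are precisely the separable exact \Cs-algebras.
For a unital algebra, the sequence can be placed inside the injective
envelope if and only if the algebra is prime and antiliminal.
We also prove Ozawa's conjecture on nuclear subalgebras of injective
envelopes for all unital separable exact \Cs-algebras that are prime or
antiliminal, and in particular for all simple ones.
\end{abstract}
\maketitle

\section{Introduction}
By Kirchberg's embedding theorem \cite{KP}, the separable exact
\Cs-algebras are precisely the \Cs-subalgebras of the Cuntz algebra $\Ot$.
The theorem does not say how closely a nuclear algebra can fit around a
given exact algebra $A$. Two forms of this question have been studied.
Is $A$ the intersection of a decreasing sequence of copies of $\Ot$?
And is there, as Ozawa conjectured \cite{Oz}, a nuclear \Cs-algebra
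between $A$ and its injective envelope $I(A)$?

Suzuki answered the first question affirmatively for
${\rm C}^\ast_{\rm r}(\Gamma)$ when $\Gamma$ is an ICC subgroup of a
hyperbolic group \cite{Suz14}. He then treated countable groups with the
approximation property (AP), along with certain crossed products and
extensions \cite{Suz17}, and realized the same group algebras as fixed
point algebras in $\Ot$ \cite{Suz20}. For an exact group without the AP,
such as ${\rm SL}(3,\mathbb{Z})$, these constructions give an algebra
between ${\rm C}^\ast_{\rm r}(\Gamma)$ and $L(\Gamma)$ which is not known
to equal ${\rm C}^\ast_{\rm r}(\Gamma)$. Recently Fima, Oppelmayer and Tao
\cite{FOT} showed that every unital separable exact \Cs-algebra is a
Wijsman limit of copies of $\Ot$, but their copies are not nested.
Our first theorem answers the question in full.

\begin{Thmint}[Theorem \ref{Thm:exact}]\label{Thmint:A}
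A \Cs-algebra is isomorphic to the intersection of a decreasing sequence
of copies of $\Ot$ if and only if it is separable and exact.
If such an algebra is unital, then the inclusions can be taken unital,
and every countably infinite group has an outer action on $\Ot$ with this
algebra as its fixed point algebra.
\end{Thmint}

Ozawa proved his conjecture for the reduced algebras of free groups
\cite{Oz}, and Kalantar and Kennedy proved it for those of all exact
groups \cite{KK}. See \cite{Bas} for recent results on permutation
representations. The next theorem determines when $\Ot$ answers both
questions at once.

\begin{Thmint}[Theorem \ref{Thm:main}]\label{Thmint:B}
For a unital separable exact \Cs-algebra $A$, the following are equivalent.
\begin{enumerate}[\upshape (1)]
\item $A$ is prime and antiliminal.
\item Some copy of $\Ot$ lies between $A$ and $I(A)$.
\item $A$ is the intersection of a decreasing sequence of
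\Cs-subalgebras of $I(A)$, each isomorphic to $\Ot$.
\end{enumerate}
\end{Thmint}

Either half of condition (1) is enough for Ozawa's conjecture.

\begin{Thmint}[Theorems \ref{Thm:prime} and \ref{Thm:anti}]\label{Thmint:C}
Let $A$ be a unital separable exact \Cs-algebra.
\begin{enumerate}[\upshape (1)]
\item If $A$ is prime, then it is the intersection of a decreasing
sequence of nuclear \Cs-subalgebras of $I(A)$.
\item If $A$ is antiliminal, then $A\subset C(X,\Ot)\subset I(A)$
for some totally disconnected compact metrizable space $X$.
\end{enumerate}
\end{Thmint}

We do not settle the whole conjecture. What remains is the case of
non-prime algebras with an essential type I ideal (Remark \ref{Rem:open}).
We record three consequences of our results.

\begin{Corint}\label{Corint:D}
\begin{enumerate}[\upshape (1)]
\item For every infinite countable exact ICC group $\Gamma$, the algebra
${\rm C}^\ast_{\rm r}(\Gamma)$ is a decreasing intersection of copies of
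$\Ot$ inside its injective envelope.
\item Every infinite dimensional simple unital separable exact
\Cs-algebra has injective envelope isomorphic to $I(\Ot)$.
\item A decreasing intersection of copies of the CAR algebra, or of the
Jiang--Su algebra $\JS$, need not be nuclear.
\end{enumerate}
\end{Corint}

To prove Theorem \ref{Thmint:A}, we detect membership in $A$ by
approximate commutation, using a form of the bicommutant theorems of
Voiculescu, Hadwin and Farah \cite{Voi,Had,Far}. We combine this with the
infinite tensor products and Bernoulli shifts of \cite{Suz14,Suz20}.
For Theorems \ref{Thmint:B} and \ref{Thmint:C}, we show that a given
faithful irreducible representation of a prime antiliminal algebra extends
uniquely along a generic embedding into $\Ot$. Unique extension is also
the route into $I(A)$ in \cite{Oz}. Our perturbation argument uses excision
of pure states \cite{AAP} and is modelled on the construction of
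approximately central unitaries by Kishimoto, Ozawa and Sakai \cite{KOS}.

\subsection*{Structure of the paper}
Section \ref{Sec:int} proves Theorem \ref{Thmint:A}.
Section \ref{Sec:ess} studies generic embeddings into $\Ot$.
These are applied to prime algebras in Section \ref{Sec:prime} and,
fiber by fiber, to antiliminal algebras in Section \ref{Sec:anti}.

\subsection*{Notation}
Inclusions and representations of unital algebras are unital, except in
the last paragraph of the proof of Theorem \ref{Thm:exact}.
We write `ucp' for `unital completely positive', and $\mathbb{B}(H)$,
$\mathbb{K}(H)$, $\mathbb{Q}(H)$ for the bounded operators, the compact
operators and the Calkin algebra.
A \Cs-algebra is \emph{antiliminal} if it has no nonzero commutative
hereditary subalgebra, or equivalently no nonzero type I ideal.
A separable prime algebra has a faithful irreducible representation.
Its image either contains $\mathbb{K}(H)$ or meets it trivially, and the
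latter happens exactly when the algebra is antiliminal \cite{Ped}.
For unital separable $A$, let $\Emb(A)$ be the Polish space of unital
embeddings $A\to\Ot$ with the point-norm topology.
We use the following results throughout.
\begin{itemize}
\item[(KP)] If $A$ is unital, separable and exact, then $\Emb(A)$ is
nonempty and any two of its elements are approximately unitarily
equivalent \cite[Theorems 2.8 and 1.13]{KP}. Hence, for any unital
homomorphism $\rho\colon\Ot\to A$, there is $\theta\in\Emb(A)$ with
$\theta\circ\rho$ as close to $\id_{\Ot}$ as we wish.
\item[(V)] Let $\sigma,\rho$ be faithful representations of a unital
separable algebra $A$ on separable Hilbert spaces, whose images contain no
nonzero compact operator. Given a finite set $F\subset A$ and $\delta>0$,
there is a unitary $U$ such that $\sigma(a)-U\rho(a)U^\ast$ is compact for
all $a\in A$ and has norm less than $\delta$ for $a\in F$ \cite{Voi}.
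\item[(O)] The algebra $\Ot$ is simple and has real rank zero, and all its
nonzero projections are equivalent. In particular its nonzero corners are
isomorphic to $\Ot$. See \cite{Ror}.
\end{itemize}

\section{Decreasing intersections}\label{Sec:int}
In the next two statements, $B$ is an infinite dimensional simple unital
separable \Cs-algebra and $A\subset B$ is a unital \Cs-subalgebra.
The first is a quantitative version of the bicommutant theorem of \cite{Far}.

\begin{Lem}\label{Lem:comm}
Let $x\in B$, let $F\subset A$ be finite, and let $\varepsilon>0$.
Then there is $h\in B$ with $0\leq h\leq1$ such that
\[
\|[h,a]\|<\varepsilon\quad(a\in F),\qquad
\|[\exp(ih),x]\|\geq\tfrac13\dist(x,A).
\]
\end{Lem}
\begin{proof}
We may assume $d:=\dist(x,A)>0$. Put $c:=0.99d$.
Take $\mu\in B^\ast$ of norm one with $\mu(A)=0$ and $\mu(x)=d$.
Write $\mu=\langle\rho(\cdot)\eta,\zeta\rangle$ with a representation
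$\rho$ on a separable space and unit vectors $\eta,\zeta$.
The projection $P_0$ onto $\overline{\rho(A)\eta}$ commutes with
$\rho(A)$, fixes $\eta$ and kills $\zeta$. Hence $\|[P_0,\rho(x)]\|\geq d$.
Let $\sigma$ be an irreducible representation of $B$ on $H$.
By (V), there is a projection $P\in\mathbb{B}(H)$ with
$\|[P,\sigma(a)]\|<\varepsilon$ for $a\in F$ and $\|[P,\sigma(x)]\|>c$.

Regard $\mathbb{B}(H)$ as a direct summand of $B^{\ast\ast}$, and take
$\nu\in B^\ast$ of norm one with ${\rm Re}\,\nu([P,x])>c$.
By Kaplansky's theorem, $P$ is in the weak$^\ast$ closure of the convex set
\[
K:=\{h\in B:0\leq h\leq1,\ {\rm Re}\,\nu([h,x])>c\}.
\]
So the convex set $\{([h,a])_{a\in F}:h\in K\}\subset\bigoplus_F B$ has a
point of norm less than $\varepsilon$ in its weak$^\ast$ closure in the
bidual. By the Hahn--Banach theorem, the set itself contains such a point.
Let $h\in K$ be a corresponding element.
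Since $\|[(h-\frac12)^j,x]\|\leq j2^{1-j}\|[h,x]\|$, the power series of
$\exp(i(h-\frac12))$ gives
\[
\|[\exp(ih),x]\|\geq(2-\exp(1/2))\|[h,x]\|\geq0.35c>d/3.\qedhere
\]
\end{proof}

Recall that a countably infinite tensor power of $\JS$ is isomorphic to
$\JS$ \cite{JS}.

\begin{Prop}\label{Prop:int}
Let $\Lambda$ be a countably infinite group. There is an embedding
$\iota\colon A\to B\otimes\JS$, homotopic to $a\mapsto a\otimes1$,
whose image is both
\begin{enumerate}[\upshape (1)]
\item the intersection of a decreasing sequence of unital subalgebras
isomorphic to $B\otimes\JS$, and
\item the fixed point algebra of an outer action of $\Lambda$ on $B\otimes\JS$.
\end{enumerate}
\end{Prop}
\begin{proof}
Take dense sequences $(a_n)_{n\geq1}$ in $A$ and $(x_n)_{n\geq1}$ in $B$,
the latter repeating each of its terms infinitely often.
Lemma \ref{Lem:comm} gives positive contractions $h_n\in B$ with
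$\|[h_n,a_j]\|<2^{-n}$ for $j\leq n$ and
$\|[\exp(ih_n),x_n]\|\geq\dist(x_n,A)/3$. By density,
\begin{equation}\label{eq:detect}
\limsup_n\|[\exp(ih_n),x]\|\geq\tfrac13\dist(x,A)\qquad(x\in B).
\end{equation}

We work in $M:=B\otimes\bigotimes_{\mathbb{N}\times\Lambda}\JS\cong B\otimes\JS$
and call $\{n\}\times\Lambda$ the $n$th layer.
Let $\gamma$ be the action of $\Lambda$ that fixes $B$ and shifts each
layer by left translation. Choose a positive $z\in\JS$ of norm one and a
state $\varphi$ on $\JS$ with $\varphi(z)=0$. Let $z_{n,t}$ be the copy of
$z$ at the site $(n,t)$. Exhaust $\Lambda$ by increasing finite symmetric
sets $S_n$. Let $|\cdot|_n$ be the word length with respect to $S_n$,
taken to be $\infty$ outside $\langle S_n\rangle$. Define
\[
k_n:=\max\{(1-2^{-n}|t|_n)z_{n,t}:|t|_n\leq2^n\}.
\]
This is the maximum of finitely many commuting positive elements.
It has norm one, the product of the states $\varphi$ vanishes on it, and
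$\|\gamma_s(k_n)-k_n\|\leq2^{-n}$ for $s\in S_n$. Put
\[
W_n:=\exp(ih_nk_n),\qquad V_n:=W_1\cdots W_n.
\]
Then $\|[W_n,a_j]\|\leq2^{-n}$ for $j\leq n$, and
$\|\gamma_s(W_n)-W_n\|\leq2^{-n}$ for $s\in S_n$. Hence the norm limits
\[
\iota(a):=\lim_nV_naV_n^\ast\quad(a\in A),\qquad
w_s:=\lim_nV_n\gamma_s(V_n^\ast)\quad(s\in\Lambda)
\]
exist. Replacing every $h_n$ by $\lambda h_n$, $0\leq\lambda\leq1$, gives
a homotopy from the inclusion to $\iota$, because the convergence is
uniform in $\lambda$.

Let $M_n\subset M$ be generated by $B$ and the layers beyond the $n$th,
and put $B_n:=V_nM_nV_n^\ast\cong B\otimes\JS$. Since $W_m\in M_n$ for
$m>n$, the algebras $B_n$ decrease and contain $\iota(A)$.
Next put
\[
\alpha_s:=\Ad w_s\circ\gamma_s=\lim_n\Ad V_n\circ\gamma_s\circ\Ad V_n^\ast.
\]
This is an action of $\Lambda$ that fixes $\iota(A)$ pointwise.
For $s\neq1$ and any $t$, the sequence $(z_{n,t})_n$ is central and
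$\|\gamma_s(z_{n,t})-z_{n,t}\|=1$. So $\gamma_s$ and $\alpha_s$ are outer.

We claim that the fixed point algebra $M^\gamma$ equals $B$.
Approximate $y\in M^\gamma$ within $\varepsilon$ by an element $y'$
supported on $B$ and the sites in $\mathbb{N}\times S$, with $S$ finite.
Choose $s$ with $sS\cap S=\emptyset$. We have
$\|y'-\gamma_s(y')\|\leq2\varepsilon$, and applying $\varphi$ at all sites
outside $\mathbb{N}\times S$ gives $\dist(y',B)\leq2\varepsilon$.
This proves the claim.

For $n\geq0$, let $E_n$ be the conditional expectation on $M$ that applies
$\varphi$ at all sites of the layers beyond the $n$th.
These maps commute with $\gamma$ and converge pointwise to the identity.
We have $E_n(W_m)=W_m$ for $m\leq n$ and $E_n(W_m)=1$ for $m>n$.
Thus all the unitaries $\gamma_s(W_m)$ lie in the multiplicative domain
of each $E_n$.

Now let $y$ belong to $\bigcap_nB_n$ or to $M^\alpha$, and put
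$y_n:=V_n^\ast E_n(y)V_n$. In the first case $y_n\in E_n(M_n)=B$.
In the second case, applying $E_n$ to $\alpha_s(y)=y$ gives
$\gamma_s(y_n)=y_n$, so again $y_n\in B$.
Therefore $y_n=E_0(y_n)=E_0(y)=:x$ for all $n$, and
\[
V_nxV_n^\ast=E_n(y)\longrightarrow y.
\]
Comparing consecutive terms gives $\|[W_n,x]\|\to0$.
Since $1$ is in the spectrum of $k_n$, we have
$\|[\exp(ih_n),x]\|\leq\|[W_n,x]\|$.
So $x\in A$ by \eqref{eq:detect}, and $y=\iota(x)$.
\end{proof}

\begin{Thm}\label{Thm:exact}
The intersections of decreasing sequences of copies of $\Ot$ are precisely
the separable exact \Cs-algebras. A unital one is such an intersection
with unital inclusions, and it is the fixed point algebra of an outer
action on $\Ot$ of any prescribed countably infinite group.
\end{Thm}
\begin{proof}
Subalgebras of $\Ot$ are separable and exact.
Conversely, let $A$ be separable and exact. If $A$ is unital, embed it in
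$\Ot$ and apply Proposition \ref{Prop:int}, noting that
$\Ot\otimes\JS\cong\Ot$ \cite[Theorem 3.8]{KP}.

In general, let $A^+$ be the unitization of $A\oplus c_0(\mathbb{N})$,
and write $A^+=\bigcap_nB_n$ with decreasing $B_n\cong\Ot$.
Put $p_n:=1-(0,\chi_{\{1,\dots,n\}})\in A^+$.
The algebras $p_nB_np_n\cong\Ot$ decrease, and their intersection is
$\bigcap_np_nA^+p_n=A$.
\end{proof}

\section{Essential embeddings}\label{Sec:ess}
An inclusion $A\subset N$ of unital \Cs-algebras is \emph{essential} if
every ucp map on $N$ that is completely isometric on $A$ is completely
isometric. If $A\subset C\subset N$, then by Arveson's extension theorem
$A\subset N$ is essential exactly when both $A\subset C$ and $C\subset N$
are. By Hamana's theorem \cite{Ham}, $I(A)$ is the unique injective
\Cs-algebra containing $A$ essentially, up to isomorphism over $A$.
The following criterion is standard.

\begin{Lem}\label{Lem:Ham}
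Let $\sigma\colon A\to\mathbb{B}(H)$ be a faithful representation.
An inclusion $A\subset N$ is essential if and only if every ucp extension
$N\to\mathbb{B}(H)$ of $\sigma$ is completely isometric.
In that case $I(N)\cong I(A)$ over $A$, so that $A\subset N\subset I(A)$.
\end{Lem}
\begin{proof}
Necessity is clear. Conversely, let $\Psi$ be a ucp map on $N$ that is
completely isometric on $A$. Extend $\sigma\circ(\Psi|_A)^{-1}$ to a ucp
map $\Psi'$ on $\Psi(N)$. Then $\Psi'\circ\Psi$ is completely isometric,
and hence so is $\Psi$. The last assertion holds because $A\subset I(N)$
is essential.
\end{proof}

\begin{Lem}\label{Lem:Gdelta}
For unital separable $A$, the essential embeddings form a $G_\delta$
subset of $\Emb(A)$.
\end{Lem}
\begin{proof}
Fix $\sigma$ as in Lemma \ref{Lem:Ham}. The ucp maps
$\Phi\colon\Ot\to\mathbb{B}(H)$ form a compact space in the
point-weak$^\ast$ topology. For $x\in\mathbb{M}_m(\Ot)$ and
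$l\in\mathbb{N}$, the conditions
\[
\Phi\circ\iota=\sigma,\qquad\|(\id\otimes\Phi)(x)\|\leq\|x\|-1/l
\]
define a closed set of pairs $(\iota,\Phi)$. By compactness, its projection
to $\Emb(A)$ is closed. Let $m$ and $l$ range over $\mathbb{N}$, and $x$
over a countable dense set. The union of these projections is the set of
non-essential embeddings.
\end{proof}

Let $f$ be a pure state on a unital separable algebra $A$, with GNS triple
$(\sigma,H,\xi)$. By Kadison's transitivity theorem, $H=\sigma(A)\xi$ and
$\ker f=L+L^\ast$, where $L:=\{a:f(a^\ast a)=0\}$.
We say that $e\in A$ \emph{peaks at} $f$ if $0\leq e\leq1$ and $f$ is the
only state taking the value $1$ at $e$. Such an element exists: take
$e=1-\sum_j2^{-j}l_j^\ast l_j$, where $(l_j)_{j\geq1}$ is dense in the
unit ball of $L$. Note that $\sigma(e)\xi=\xi$.
Given an inclusion $A\subset N$, we say that $A$ is
\emph{dense in $N$ at $e$} if
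\[
\inf\{\|(x-a)e^n\|:a\in A,\ n\in\mathbb{N}\}=0\qquad\text{for all }x\in N.
\]

\begin{Lem}\label{Lem:unique}
If $A$ is dense in $N$ at $e$, then $\sigma$ has a unique ucp extension
$N\to\mathbb{B}(H)$, and this extension is a representation.
\end{Lem}
\begin{proof}
Extend $f$ to a state on $N$, with GNS representation $\tilde\sigma$ on
$\tilde H\supset H$. Since $\tilde\sigma(e)\xi=\xi$, we have
\[
\|\tilde\sigma(x)\xi-\sigma(a)\xi\|\leq\|(x-a)e^n\|\qquad(x\in N,\ a\in A).
\]
Hence $\tilde H=H$, and $\tilde\sigma$ extends $\sigma$.
Any ucp extension $\Phi$ of $\sigma$ is an $A$-bimodule map, so it
satisfies the same estimate. Thus $\Phi(x)\xi=\tilde\sigma(x)\xi$ for all
$x\in N$. Replacing $x$ by $xa$ gives $\Phi=\tilde\sigma$.
\end{proof}

For the rest of this section, $A$ is unital, separable and exact, the
element $e$ peaks at $f$, and $\sigma$ is faithful with
$\sigma(A)\cap\mathbb{K}(H)=0$. The next lemma is the key step.
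It pushes a high power of $e$ under a prescribed projection while hardly
moving a given finite subset of $A$.

\begin{Lem}\label{Lem:shrink}
Suppose that $A\subset\Ot$, and let $q\in\Ot$ be a nonzero projection with
$eq=q$. Given a finite set $F\subset A$ and $\delta>0$, there are
unitaries $u_n\in\Ot$ and integers $m_n\geq1$ such that
\begin{enumerate}[\upshape (1)]
\item $\limsup_n\|[u_n,a]\|<\delta$ for $a\in F$,
\item $\|(1-q)u_ne^{m_n}\|\to0$,
\item $\|\omega\circ\Ad u_n^\ast-\omega\|\to0$ for every state $\omega$ on
$\Ot$ whose restriction to $A$ is pure and not unitarily equivalent to $f$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $R$ be a nonzero projection in a \Cs-algebra containing $A$, and
suppose that $eR=R$. For each state $\psi$ on the corner of $R$, the state
$a\mapsto\psi(RaR)$ takes the value $1$ at $e$. Hence
\begin{equation}\label{eq:excise}
RaR=f(a)R\qquad(a\in A).
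\end{equation}
It follows that $1$ is not isolated in the spectrum of $e$. Otherwise
$R=\chi_{\{1\}}(e)$ would belong to $A$, and $\sigma(R)$ would have rank one.

Fix $n$. Choose $t<1$ such that the spectrum of $e$ meets the interval
$(1-1/n,t)$, and choose $m_n$ with $t^{m_n}<1/n$.
The corner $(1-q)\Ot(1-q)$ has real rank zero, so $e$ is a limit of
positive contractions $e'$ with finite spectrum and $e'q=q$.
Take $e'$ so close to $e$ that its spectrum meets $(1-1/n,t)$ and that
$\|e-e'\|$ and $\|e^{m_n}-(e')^{m_n}\|$ are less than $1/n$. Put
\[
P_n:=\chi_{[t,1]}(e'),\qquad r_n:=\chi_{(1-1/n,t)}(e'),\qquad R_n:=P_n+r_n.
\]
Then $q\leq P_n$, $r_n\neq0$, and
\begin{equation}\label{eq:PR}
\|(1-e)R_n\|\leq2/n,\qquad\|(1-P_n)e^{m_n}\|\leq2/n.
\end{equation}
By (O), there are partial isometries $v_n$ from $P_n$ to $r_n$ and $w_n$
from $r_n$ to $q$. The elements $z_n:=\frac\pi2(v_n+v_n^\ast)$ and
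$z_n':=\frac\pi2(w_n+w_n^\ast)$ of $R_n\Ot R_n$ have norm $\pi/2$. They
satisfy $\exp(iz_n)P_n=iv_n$ and $\exp(iz_n')r_n=iw_n$. Hence
\begin{equation}\label{eq:rotate}
(1-q)\exp(iz_n')\exp(iz_n)P_n=-(1-q)w_nv_n=0.
\end{equation}

The finite rank projections fixing $\xi$ form an approximate unit of
$\mathbb{K}(H)$, and their convex hull contains a quasicentral one.
So there is a finite rank positive contraction $k$ with $k\xi=\xi$ and
$\|[k,\sigma(a)]\|<\delta/\pi$ for $a\in F$.
For $a,b\in A$, let $T_{a,b}$ be the operator
$\langle\,\cdot\,,\sigma(b)\xi\rangle\sigma(a)\xi$.
Write $k=\sum_jT_{a_j,a_j}$ as a finite sum, and define
\[
h_n:=\sum_ja_jz_na_j^\ast,\qquad h_n':=\sum_ja_jz_n'a_j^\ast,\qquad
u_n:=\exp(ih_n')\exp(ih_n).
\]

We check (1) and (2) in $\ell^\infty(\mathbb{N},\Ot)/c_0(\mathbb{N},\Ot)$,
dropping the index $n$ to denote the class of a sequence.
By \eqref{eq:PR} we have $eR=R$, so \eqref{eq:excise} applies.
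Let $C$ be the corner of $R$. By \eqref{eq:excise}, the formula
\[
\Theta(T_{a,b}\otimes y):=ayb^\ast\qquad(a,b\in A,\ y\in C)
\]
defines a $\ast$-homomorphism on the algebraic tensor product of the finite
rank operators with $C$. This domain is a directed union of matrix algebras
over $C$, so $\Theta$ is contractive.
Since $h=\Theta(k\otimes z)$, we have $[h,a]=\Theta([k,\sigma(a)]\otimes z)$,
and likewise for $h'$. Both commutators have norm less than $\delta/2$ for
$a\in F$, which gives (1). For $y\in C$, the equality $k\xi=\xi$ gives
\[
hy=\Theta(k\otimes z)\Theta(T_{1,1}\otimes y)=\Theta(T_{1,1}\otimes zy)=zy,
\]
and likewise $h'y=z'y$. Hence $uP=\exp(iz')\exp(iz)P$.
Now (2) follows from \eqref{eq:PR} and \eqref{eq:rotate}.

Finally let $\omega$ be as in (3), with GNS representation $\rho$ and cyclic
vector $\zeta$. The representation of $A$ on $\overline{\rho(A)\zeta}$ is
irreducible and inequivalent to $\sigma$, so $f$ is not one of its vector
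states. Thus $\rho(e)$ fixes no nonzero vector in this subspace, and
$\rho(e^ma_j^\ast)\zeta\to0$ as $m\to\infty$. By \eqref{eq:PR},
\[
\limsup_n\|\rho(R_na_j^\ast)\zeta\|\leq\|\rho(e^ma_j^\ast)\zeta\|
\qquad\text{for every }m.
\]
Hence $\rho(h_n)\zeta\to0$ and $\rho(h_n')\zeta\to0$.
This gives $\rho(u_n)\zeta\to\zeta$ and proves (3).
\end{proof}

For $x\in\Ot$ and $\varepsilon>0$, define an open subset of $\Emb(A)$ by
\[
U(x,\varepsilon):=\{\iota:\|(x-\iota(a))\iota(e)^m\|<\varepsilon
\text{ for some }a\in A,\ m\in\mathbb{N}\}.
\]
Let $S(\Ot)$ be the state space of $\Ot$ with the weak$^\ast$ topology.

\begin{Prop}\label{Prop:generic}
Let $r\geq0$, and let $g_1,\dots,g_r$ be pure states on $A$, none of them
unitarily equivalent to $f$. Put
\[
\Omega:=\{(\iota,\omega_1,\dots,\omega_r)\in\Emb(A)\times S(\Ot)^r:
\omega_j\circ\iota=g_j\text{ for all }j\}.
\]
For each $x$ and $\varepsilon$, the points with $\iota\in U(x,\varepsilon)$
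are dense in $\Omega$. Consequently the points with $\iota$ essential are
dense in $\Omega$.
\end{Prop}
\begin{proof}
Fix $(\iota,\omega_1,\dots,\omega_r)\in\Omega$, finite sets $F\subset A$
and $G\subset\Ot$, and $0<\delta<\varepsilon/3$.
By (V), there is a representation $\rho$ of $\Ot$ on $H$ such that
$\sigma(a)-\rho(\iota(a))$ is compact for all $a\in A$ and has norm less
than $\delta$ for $a\in F$. The algebra $D:=\rho(\Ot)+\mathbb{K}(H)$ is
nuclear and contains $\sigma(A)$. Its quotient map $Q\colon D\to\Ot$
satisfies $Q\circ\rho=\id$ and $Q\circ\sigma=\iota$.
By (KP), take $\theta\in\Emb(D)$ with
\[
\|\theta(\rho(y))-y\|<\delta\qquad(y\in\iota(F)\cup G\cup\{x\}).
\]
Put $\iota':=\theta\circ\sigma$, and choose states $\omega_j'$ on $\Ot$
with $\omega_j'\circ\theta=\omega_j\circ Q$.
Then $\omega_j'\circ\iota'=g_j$. Moreover $\iota'$ is within $2\delta$ of
$\iota$ on $F$, and $\omega_j'$ is within $\delta$ of $\omega_j$ on $G$.

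Choose $a_0\in A$ with $\sigma(a_0)\xi=\rho(x)\xi$. Let $p\in D$ be the
projection onto $\mathbb{C}\xi$, and put $q:=\theta(p)$. Then
\[
\iota'(e)q=q,\qquad\|(x-\iota'(a_0))q\|=\|(x-\theta(\rho(x)))q\|<\delta.
\]
Apply Lemma \ref{Lem:shrink} to the embedding $\iota'$, the projection $q$
and the set $F\cup\{a_0\}$. Put $\iota_n:=\Ad u_n\circ\iota'$ and
$\omega_{j,n}:=\omega_j'\circ\Ad u_n^\ast$. These define points of $\Omega$.
For large $n$, they are within $3\delta$ of the original point on $F$ and
$G$, and
\begin{align*}
\|(x-\iota_n(a_0))\iota_n(e)^{m_n}\|
&\leq\|\iota_n(a_0)-\iota'(a_0)\|+\|(x-\iota'(a_0))q\|\\
&\quad+\|x-\iota'(a_0)\|\,\|(1-q)u_n\iota'(e)^{m_n}\|<3\delta.
\end{align*}
This proves the first assertion.

The space $\Omega$ is closed in $\Emb(A)\times S(\Ot)^r$, hence Polish.
Let $x$ run through a countable dense set and let $\varepsilon=1/l$,
$l\in\mathbb{N}$. By Baire's theorem, the points for which $\iota(A)$ is
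dense in $\Ot$ at $\iota(e)$ form a dense subset of $\Omega$.
For such $\iota$, Lemma \ref{Lem:unique} shows that the only ucp extension
of $\sigma\circ\iota^{-1}$ is a representation of $\Ot$, which is faithful
by simplicity. So $\iota$ is essential by Lemma \ref{Lem:Ham}.
\end{proof}

\section{Prime case}\label{Sec:prime}
The case $r=0$ of Proposition \ref{Prop:generic} already places $\Ot$
between $A$ and $I(A)$. To obtain a decreasing sequence, we need essential
subalgebras of $\Ot$ that stay away from a given element. Two states that
agree on the subalgebra will certify this, much as pairs of boundary points
do in \cite{Suz14}.

\begin{Lem}\label{Lem:step}
Let $A$ be unital, separable, exact, prime and antiliminal.
Let $\mathcal{U}$ be an open neighborhood of $\iota\in\Emb(A)$, and let
$x\in\Ot$ be self-adjoint. Then there are an essential embedding
$\iota'\in\mathcal{U}$ and a subalgebra $B'\cong\Ot$ such that
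\[
\iota'(A)\subset B'\subset\Ot,\qquad
\dist(x,B')\geq\tfrac18\dist(x,\iota(A)).
\]
\end{Lem}
\begin{proof}
Put $d:=\dist(x,\iota(A))$. If $d=0$, take $B'=\Ot$ and use Proposition
\ref{Prop:generic}. Assume $d>0$. Lemma \ref{Lem:comm} gives a unitary $u$
with $\|uxu^\ast-x\|\geq d/3$ and with $\Ad u^\ast\circ\iota$ as close to
$\iota$ as we wish. Take a pure state $g$ on $\Ot$ with
$|g(uxu^\ast)-g(x)|\geq d/3$. By (KP), there is
$\theta\in\Emb(\Ot\oplus\Ot)$ for which $b\mapsto\theta(b,b)$ is as close
to the identity as we wish. Define $\kappa\in\Emb(\Ot)$ by
$\kappa(b):=\theta(b,u^\ast bu)$, and choose states $\omega_1,\omega_2$ on
$\Ot$ with
\[
\omega_1(\theta(b,c))=g(b),\qquad\omega_2(\theta(b,c))=g(ucu^\ast).
\]
Then $\omega_1\circ\kappa=\omega_2\circ\kappa=g$. If $u$ and then $\theta$
are chosen with small enough errors, we have
\begin{equation}\label{eq:open}
\kappa\circ\iota\in\mathcal{U},\qquad|\omega_1(x)-\omega_2(x)|>d/4.
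\end{equation}

The algebra $\Ot$ is not of type I, so it has a pure state $f$ inequivalent
to $g$. Apply Proposition \ref{Prop:generic} to $\Ot$, with $r=2$ and
$g_1=g_2=g$. Since the conditions \eqref{eq:open} are open, we can perturb
$(\kappa,\omega_1,\omega_2)$ within $\Omega$ so that they persist and
$\kappa$ becomes essential. Put $B':=\kappa(\Ot)$.
The two states agree on $B'$, so $\dist(x,B')\geq d/8$.
Finally, Proposition \ref{Prop:generic} for $A$, with $r=0$, perturbs
$\kappa\circ\iota\colon A\to B'$ to an essential embedding
$\iota'\colon A\to B'$ that still belongs to $\mathcal{U}$.
By transitivity, $\iota'$ is essential as an embedding into $\Ot$.
\end{proof}

We can now prove Theorem \ref{Thmint:B}.

\begin{Thm}\label{Thm:main}
Let $A$ be unital, separable and exact. If $A$ is prime and antiliminal,
then it is the intersection of a decreasing sequence of copies of $\Ot$ in
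$I(A)$. Conversely, if a copy of $\Ot$ lies between $A$ and $I(A)$, then
$A$ is prime and antiliminal.
\end{Thm}
\begin{proof}
Assume that $A$ is prime and antiliminal. Fix a complete metric on
$\Emb(A)$. By Lemma \ref{Lem:Gdelta}, the set of essential embeddings is an
intersection $\bigcap_{n\geq0}\mathcal{G}_n$ of open sets.
Take a dense sequence $(x_n)_{n\geq0}$ in the self-adjoint part of $\Ot$
that repeats each term infinitely often. Start with $B_0:=\Ot$,
$\mathcal{U}_{-1}:=\Emb(A)$ and an essential $\iota_0\in\Emb(A)$.

Suppose that we have $B_n\cong\Ot$ in $B_0$, an open set
$\mathcal{U}_{n-1}$, and an essential embedding
$\iota_n\in\mathcal{U}_{n-1}$ with $\iota_n(A)\subset B_n$.
Choose a self-adjoint $y_n\in B_n$ and an element $a_n\in A$ with
\begin{align*}
\|x_n-y_n\|&<\dist(x_n,B_n)+2^{-n},\\
\|y_n-\iota_n(a_n)\|&<\dist(y_n,\iota_n(A))+2^{-n}.
\end{align*}
Take an open neighborhood $\mathcal{U}_n$ of $\iota_n$, of diameter less
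than $2^{-n}$ and with closure in $\mathcal{U}_{n-1}\cap\mathcal{G}_n$, such
that $\|\iota(a_n)-\iota_n(a_n)\|<2^{-n}$ for all $\iota\in\mathcal{U}_n$.
Lemma \ref{Lem:step}, applied inside $B_n$, gives a copy
$B_{n+1}\subset B_n$ of $\Ot$ and $\iota_{n+1}\in\mathcal{U}_n$ such that
$\iota_{n+1}(A)\subset B_{n+1}$, the inclusion $\iota_{n+1}(A)\subset B_n$
is essential, and
\[
\dist(y_n,\iota_n(A))\leq8\dist(y_n,B_{n+1}).
\]
The inclusion $B_n\subset B_0$ is essential because $\iota_n$ is.
Hence $\iota_{n+1}$ is essential, and the induction continues.

The embeddings $\iota_n$ converge to some $\iota\in\bigcap_n\mathcal{U}_n$.
This embedding is essential and $\iota(A)\subset\bigcap_nB_n$.
Conversely, let $x\in\bigcap_nB_n$ be self-adjoint, and pass to a
subsequence along which $x_n\to x$. Along it we have $y_n\to x$, and
\[
\|y_n-\iota(a_n)\|\leq8\|y_n-x\|+2^{1-n}\longrightarrow0.
\]
So $x\in\iota(A)$. Thus $\bigcap_nB_n=\iota(A)$, and Lemma \ref{Lem:Ham}
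embeds $B_0$ into $I(A)$ over $A$.

For the converse, let $A\subset\Ot$ be essential and represent $\Ot$ on a
Hilbert space $H$. Suppose that $J_1,J_2$ are nonzero ideals of $A$ with
$J_1J_2=0$, and let $P$ be the projection onto $\overline{J_1H}$.
The ucp map $x\mapsto PxP+(1-P)x(1-P)$ fixes $A$ and kills $J_1\Ot J_2$,
which is nonzero by simplicity. This is impossible, so $A$ is prime.
If $A$ were not antiliminal, it would have a faithful representation
$\sigma$ and a projection $p$ with $\sigma(p)$ of rank one.
A ucp extension of $\sigma$ would map $p\Ot p$ into $\mathbb{C}\sigma(p)$,
so it would not be isometric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corint:D}]
In (1), the algebra is weakly dense in the ${\rm II}_1$ factor $L(\Gamma)$,
hence prime and antiliminal. The algebras in (2) are also prime and
antiliminal. So both statements follow from Theorem \ref{Thm:main} and
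Lemma \ref{Lem:Ham}. The two algebras in (3) absorb $\JS$ \cite{JS}, and
they contain unital non-nuclear subalgebras because they are not of type I
\cite{Bla85}. Apply Proposition \ref{Prop:int}.
\end{proof}

For prime algebras that contain the compact operators, we need three
further known results. Let $C$ be a unital separable \Cs-algebra.
\begin{enumerate}[(a)]
\item The group of semisplit extensions of $C$ by $\mathbb{K}(H)$ is
naturally isomorphic to $KK^1(C,\mathbb{C})$. Each class is represented by
a unital embedding $C\to\mathbb{Q}(H)$, which is unique up to conjugation
by a unitary of $\mathbb{Q}(H)$ \cite[Sections 15 and 17]{Bla}.
\item A quotient of an exact algebra is exact. A quotient map of a unital
separable exact algebra with nuclear kernel has a ucp section.
See \cite{EH} and \cite[Chapter 9 and Appendix C]{BO}.
\item If $C$ is exact and $B$ is a unital Kirchberg algebra, then every
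class in $KK(C,B)$ sending $[1_C]_0$ to $[1_B]_0$ is induced by a unital
embedding. This is due to Kirchberg; see \cite[Theorem A]{Gab}.
\end{enumerate}

\begin{Thm}\label{Thm:prime}
Every unital separable exact prime \Cs-algebra $A$ is the intersection of a
decreasing sequence of nuclear \Cs-subalgebras of $I(A)$.
\end{Thm}
\begin{proof}
By Theorem \ref{Thm:main}, we may assume
$\mathbb{K}(H)\subset A\subset\mathbb{B}(H)$ with $H$ separable. The finite
dimensional case is trivial, so let $\dim H=\infty$.
A ucp map on $\mathbb{B}(H)$ that fixes $\mathbb{K}(H)$ is the identity,
so $I(A)=\mathbb{B}(H)$ by Lemma \ref{Lem:Ham}.
Put $C:=A/\mathbb{K}(H)$, and let $\tau\colon C\to\mathbb{Q}(H)$ be the
inclusion. By (b), $C$ is exact and $\tau$ is semisplit.

Take a unital Kirchberg algebra $B$ that satisfies the UCT and has
$K_0(B)=0$ and $K_1(B)=\mathbb{Z}$ \cite[Section 4.3]{Ror}.
It is $KK$-equivalent to $C_0(\mathbb{R})$, so there is an invertible class
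$y\in KK^1(B,\mathbb{C})$. By (c), there is a unital embedding
$\kappa\colon C\to B$ with $\kappa^\ast(y)=[\tau]$; the condition on the
units is automatic because $K_0(B)=0$.
The inclusion $B\to B\otimes\JS$ is a $KK$-equivalence. So by (a) there is a
unital embedding $\tau'\colon B\otimes\JS\to\mathbb{Q}(H)$ whose class
restricts to $y$.

Proposition \ref{Prop:int} gives an embedding
$\iota\colon C\to B\otimes\JS$, homotopic to $\kappa\otimes1$, whose image
is the intersection of decreasing nuclear subalgebras $B_n$.
We have $[\tau'\circ\iota]=[\tau]$, so after conjugating $\tau'$ we may
assume $\tau'\circ\iota=\tau$. The preimages of the algebras $\tau'(B_n)$
in $\mathbb{B}(H)$ are nuclear, and they decrease to $A$.
\end{proof}

\section{Antiliminal case}\label{Sec:anti}
In this section, $A$ is unital, separable, exact and antiliminal.
We apply Proposition \ref{Prop:generic} to countably many primitive
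quotients at once. The first lemma selects these quotients.

\begin{Lem}\label{Lem:points}
There is a countable dense subset $\{\fp_j:j\in J\}$ of $\Prim(A)$ such that
each $A/\fp_j$ is antiliminal and each function $\fp\mapsto\|a+\fp\|$,
$a\in A$, is continuous at each $\fp_j$.
\end{Lem}
\begin{proof}
The space $\Prim(A)$ is a second countable Baire space, and the norm
functions are lower semicontinuous \cite[Chapter 4]{Ped}.
So each of them is continuous at a comeager set of points. Since $A$ is
separable, their common points of continuity are comeager too.

For $b\in A_+$, let $Y_b$ be the set of $\fp$ such that $b\notin\fp$ and the
image of $bAb$ in $A/\fp$ is commutative. This is the intersection of an
open set and a closed set. If it contained the open set of a nonzero ideal
$L$, then $\overline{bLb}$ would be a nonzero commutative hereditary
subalgebra of $A$. Hence $Y_b$ is nowhere dense.

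Suppose that $A/\fp$ is not antiliminal. Then some $a\in A_+$ is a rank one
projection in a faithful irreducible representation of $A/\fp$.
If $a'\in A_+$ and $\|a-a'\|<1/2$, then $b:=(a'-1/2)_+$ has rank one in this
representation, so $\fp\in Y_b$. We can take $a'$ from a fixed countable
set, so such $\fp$ form a meager set. The ideals with both required
properties are thus comeager, and we take a countable dense set of them.
\end{proof}

For each $j$, fix a pure state $f_j$ whose GNS representation
$(\sigma_j,H_j)$ has kernel $\fp_j$, and an element $e_j\in A$ peaking at
$f_j$. Fix a countable dense set $A_0\subset A$ and a countable dense set
$T\subset(0,\infty)$ that avoids the numbers $\|a+\fp_j\|$ for $a\in A_0$
and $j\in J$. Let $C(X)\subset\ell^\infty(J)$ be the unital \Cs-algebra
generated by the characteristic functions
\[
\chi_{a,t}\quad\text{of the sets}\quad\{j:\|a+\fp_j\|>t\}
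\qquad(a\in A_0,\ t\in T).
\]
Then $X$ is compact, metrizable and totally disconnected, and the
evaluations $x_j$ at $j\in J$ are dense in $X$. For every $a\in A$, there is
$\nu_a\in C(X)$ with $\nu_a(x_j)=\|a+\fp_j\|$ for all $j$.
Let $\mathcal{E}$ be the Polish space of unital homomorphisms
$\theta=(\theta_y)_{y\in X}\colon A\to C(X,\Ot)$ satisfying
\[
\|\theta_y(a)\|=\nu_a(y)\qquad(a\in A,\ y\in X).
\]
They are all injective, since $\bigcap_j\fp_j=0$.

\begin{Lem}\label{Lem:field}
The space $\mathcal{E}$ is nonempty. Moreover $\nu_{e_j}(y)<1$ whenever
$y\neq x_j$.
\end{Lem}
\begin{proof}
Let $D\subset\prod_jA/\fp_j$ be the \Cs-algebra generated by $A$ and $C(X)$.
It is a quotient of $A\otimes C(X)$, hence exact.
The sums $\sum_l\chi_{V_l}a_l$, with $(V_l)$ a clopen partition of $X$ and
$a_l\in A$, are dense in $D$. The norm of such a sum in the fiber at
$y\in V_l$ is $\nu_{a_l}(y)$. So $D$ is a continuous field over $X$.
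By Kirchberg's appendix to \cite{Blan}, every unital separable exact
continuous field over a compact metrizable space $X$ has a unital
$C(X)$-linear embedding into $C(X,\Ot)$. Such an embedding preserves the
fiber norms, so its restriction to $A$ belongs to $\mathcal{E}$.

Suppose that $\nu_{e_j}(y)=1$. Let $L$ be the kernel of the \Cs-seminorm
$a\mapsto\nu_a(y)$. Some state on $A/L$ takes the value $1$ at $e_j$, and it
must be $f_j$. Hence $L\subset\fp_j$.
Take a sequence $x_{j(l)}\to y$. If $a\notin\fp_j$, then $\nu_a(y)>0$, so
$a\notin\fp_{j(l)}$ for large $l$. This means that $\fp_{j(l)}\to\fp_j$ in
$\Prim(A)$. By Lemma \ref{Lem:points},
$\|a+\fp_{j(l)}\|\to\|a+\fp_j\|$ for all $a$. By the choice of $T$, it
follows that $\chi_{a,t}(j(l))\to\chi_{a,t}(j)$ for all $a\in A_0$ and
$t\in T$. So $y=x_j$.
\end{proof}

\begin{Thm}\label{Thm:anti}
Some $\theta\in\mathcal{E}$ is essential. Hence
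$A\subset C(X,\Ot)\subset I(A)$.
\end{Thm}
\begin{proof}
For $\theta\in\mathcal{E}$, let $\theta^j\in\Emb(A/\fp_j)$ be the embedding
induced by $\theta_{x_j}$. Proposition \ref{Prop:generic} applies to
$A/\fp_j$, the state $f_j$ and the image of $e_j$. It gives dense open sets
$U_j(b,\varepsilon)\subset\Emb(A/\fp_j)$ for $b\in\Ot$ and $\varepsilon>0$.

We claim that the open set $\{\theta:\theta^j\in U_j(b,\varepsilon)\}$ is
dense in $\mathcal{E}$. Fix $\theta$, a finite set $F\subset A$ and
$\delta>0$. The unitary orbit of $\theta^j$ is dense by (KP). So there is a
unitary $u\in\Ot$ with $\Ad u\circ\theta^j\in U_j(b,\varepsilon)$ and
$\|[u,\theta_{x_j}(a)]\|<\delta$ for $a\in F$.
These inequalities persist on a clopen neighborhood $V$ of $x_j$.
Conjugating $\theta$ by $\chi_Vu+\chi_{X\setminus V}$ proves the claim.

By Baire's theorem, there is $\theta\in\mathcal{E}$ such that, for every
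$j$, the algebra $\theta_{x_j}(A)$ is dense in $\Ot$ at $\theta_{x_j}(e_j)$.
By Lemma \ref{Lem:unique}, there are representations $\rho_j$ of $\Ot$ on
$H_j$ with $\rho_j\circ\theta_{x_j}=\sigma_j$.

We next show that $\theta(A)$ is dense in $N:=C(X,\Ot)$ at $\theta(e_j)$.
Given $z\in N$ and $\varepsilon>0$, choose $a\in A$ and $m$ such that
\[
\|(z(y)-\theta_y(a))\theta_y(e_j)^m\|<\varepsilon
\]
at $y=x_j$. This inequality holds on an open neighborhood $V$ of $x_j$, and
it remains true there when $m$ is increased.
By Lemma \ref{Lem:field} and compactness, $\|\theta_y(e_j)\|$ is bounded by a
constant less than $1$ on $X\setminus V$. So for large $m$ the inequality
holds on all of $X$, as required.

Identify $A$ with $\theta(A)$. By Lemma \ref{Lem:unique}, the only ucp
extension of $\sigma_j$ to $N$ is $z\mapsto\rho_j(z(x_j))$.
Therefore any ucp extension of $\bigoplus_j\sigma_j$ compresses to this map
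on each $H_j$. Since the $\rho_j$ are faithful and the $x_j$ are dense, the
extension is completely isometric. Lemma \ref{Lem:Ham} finishes the proof.
\end{proof}

\begin{Rem}\label{Rem:open}
Let now $A$ be any unital separable exact \Cs-algebra. Let $L$ be its largest
type I ideal, and write $\perp$ for annihilators.
Then $A_1:=A/L^\perp$ contains $L$ as an essential ideal, and
$A_2:=A/L^{\perp\perp}$ is antiliminal.
The image of $A$ in $A_1\oplus A_2$ contains the essential ideal
$L\oplus L^\perp$, so $I(A)=I(A_1)\oplus I(A_2)$.
By Theorem \ref{Thmint:C}, Ozawa's conjecture holds for $A$ whenever it
holds for $A_1$, for instance when $A_1$ is nuclear or prime.

We leave open the case of a general algebra with an essential type I ideal.
It contains a weak form of the AF embedding problem, for which see \cite{Sch}.
Indeed, let $C$ be unital, separable, exact and quasidiagonal. Embed it in
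$\prod_k\mathbb{M}_{n_k}/\bigoplus_k\mathbb{M}_{n_k}$ with a ucp lift.
The preimage of $C$ is exact and has injective envelope
$\prod_k\mathbb{M}_{n_k}$. The conjecture for this preimage would embed $C$
into a nuclear quasidiagonal \Cs-algebra.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{AAP} C.~A. Akemann, J. Anderson, G.~K. Pedersen,
\emph{Excising states of \Cs-algebras}, Canad. J. Math. 38 (1986), 1239--1260.
\bibitem{Bas} J. Bassi, \emph{Boundary amenability and the
Furstenberg--Hamana boundary of a permutation representation}, arXiv:2612.21030.
\bibitem{Bla85} B. Blackadar, \emph{Nonnuclear subalgebras of \Cs-algebras},
J. Operator Theory 14 (1985), 347--350.
\bibitem{Bla} B. Blackadar, \emph{$K$-theory for operator algebras},
2nd ed., Cambridge University Press, 1998.
\bibitem{Blan} E. Blanchard, \emph{Subtriviality of continuous fields of
nuclear \Cs-algebras}, with an appendix by E. Kirchberg,
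J. Reine Angew. Math. 489 (1997), 133--149.
\bibitem{BO} N.~P. Brown, N. Ozawa, \emph{\Cs-algebras and
finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem{EH} E.~G. Effros, U. Haagerup, \emph{Lifting problems and local
reflexivity for \Cs-algebras}, Duke Math. J. 52 (1985), 103--128.
\bibitem{Far} I. Farah, \emph{A new bicommutant theorem},
Pacific J. Math. 288 (2017), 69--85.
\bibitem{FOT} P. Fima, H. Oppelmayer, L. Tao,
\emph{Random \Cs-subalgebras}, arXiv:2610.28295.
\bibitem{Gab} J. Gabe, \emph{Classification of $\mathcal{O}_\infty$-stable
\Cs-algebras}, Mem. Amer. Math. Soc. 293 (2024); arXiv:1910.06504.
\bibitem{Had} D. Hadwin, \emph{An asymptotic double commutant theorem for
\Cs-algebras}, Trans. Amer. Math. Soc. 244 (1978), 273--297.
\bibitem{Ham} M. Hamana, \emph{Injective envelopes of operator systems},
Publ. Res. Inst. Math. Sci. 15 (1979), 773--785.
\bibitem{JS} X. Jiang, H. Su, \emph{On a simple unital projectionless
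\Cs-algebra}, Amer. J. Math. 121 (1999), 359--413.
\bibitem{KK} M. Kalantar, M. Kennedy, \emph{Boundaries of reduced
\Cs-algebras of discrete groups}, J. Reine Angew. Math. 727 (2017), 247--267.
\bibitem{KP} E. Kirchberg, N.~C. Phillips, \emph{Embedding of exact
\Cs-algebras in the Cuntz algebra $\Ot$},
J. Reine Angew. Math. 525 (2000), 17--53.
\bibitem{KOS} A. Kishimoto, N. Ozawa, S. Sakai, \emph{Homogeneity of the pure
state space of a separable \Cs-algebra}, Canad. Math. Bull. 46 (2003), 365--372.
\bibitem{Oz} N. Ozawa, \emph{Boundaries of reduced free group \Cs-algebras},
Bull. Lond. Math. Soc. 39 (2007), 35--38.
\bibitem{Ped} G.~K. Pedersen, \emph{\Cs-algebras and their automorphism
groups}, Academic Press, 1979.
\bibitem{Ror} M. R{\o}rdam, \emph{Classification of nuclear, simple
\Cs-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.
\bibitem{Sch} C. Schafhauser, \emph{On the AF embedding problem},
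arXiv:2611.27471.
\bibitem{Suz14} Y. Suzuki, \emph{Realization of hyperbolic group \Cs-algebras
as decreasing intersection of Cuntz algebras $\Ot$}, arXiv:1406.2740.
\bibitem{Suz17} Y. Suzuki, \emph{Group \Cs-algebras as decreasing intersection
of nuclear \Cs-algebras}, Amer. J. Math. 139 (2017), 681--705.
\bibitem{Suz20} Y. Suzuki, \emph{On pathological properties of fixed point
algebras in Kirchberg algebras}, arXiv:1905.13004.
\bibitem{Voi} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann
theorem}, Rev. Roumaine Math. Pures Appl. 21 (1976), 97--113.
\end{thebibliography}
\end{document}
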